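\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title{Relaxation and eventual regularity in the Mullins--Sekerka problem: large data and arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove optimal rates of relaxation to a planar interface for weak solutions of the Mullins--Sekerka problem in every dimension $d\ge2$. The initial excess energy and $\dot H^{-1}$ distance only need to be finite. Neither smallness nor graph structure is assumed. For every $d\ge3$ we also show that a weak solution with initial excess energy $E_0$ is a classical graph solution after a time of order $E_0^{3/(d-1)}$, and we obtain the sharp constant in the energy decay.

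\medskip\noindent\emph{Mathematics Subject Classification:} 35B40, 35B65, 35R35.

\noindent\emph{Keywords:} Mullins--Sekerka; relaxation rates; relative energy; eventual regularity.
\end{abstract}

\section{Introduction}

In the Mullins--Sekerka model \cite{MS}, a phase $\Omega(t)\subset\R^d$ with indicator function $u$ evolves according to
\[
\partial_tu=\Delta f\quad\text{in }\R^d,\qquad f=\text{mean curvature}\quad\text{on }\partial\Omega .
\]
We study its relaxation to a half-space. Let $n=d-1$, write points as $(x,z)\in\R^n\times\R$, let $\nu=(\nu',\nu_z)$ be the outer normal of $\Omega$, and set $\chi=u-\one_{z<0}$. The squared distance, excess energy, and dissipation are
\[
H=\|\chi\|_{\dot H^{-1}(\R^d)}^2,\qquad E=\int(1-\nu_z)\,dS,\qquad D=\int_{\R^d}|\nabla f|^2 .
\]
Initial values carry the index $0$.

Chugreeva, Otto, and Westdickenberg \cite{COW} considered global smooth graph solutions $z=h(x,t)$ in $d=2$. Assuming $|h_x(\cdot,0)|\le1$ and $E_0^2D_0\ll1$, they proved $H\lesssim H_0$, $E\lesssim H_0/t$, and
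\begin{equation}\label{cow}
D\lesssim H_0t^{-2},\qquad \|h\|_\infty+t^{1/3}\|h_x\|_\infty\lesssim H_0^{1/2}t^{-1/3}\qquad\text{for }t\gg H_0^{3/4}.
\end{equation}
Our aim is to dispense with the smallness, the graph structure, and the restriction on the dimension.

\begin{rem}[Scaling and the critical dimension]
If lengths scale like $\lambda$ and time like $\lambda^3$, then $H$, $E$, $D$ scale like $\lambda^{d+2}$, $\lambda^{d-1}$, $\lambda^{d-4}$. Earlier arguments control the slope by a scale invariant product of powers of $E$ and $D$, and this requires $d\le3$. For $d\ge5$, a plane together with a tiny ball has $H$, $E$, and $D$ all small, so graph structure has to come from the dynamics.
\end{rem}

Since large data can develop singularities, we work with weak solutions. The interface may have multiplicity.

\begin{defn}\label{def}
A \emph{configuration} consists of $u:\R^d\to\{0,1\}$ and a Radon measure $S\ge0$ on pairs $(p,\nu)\in\R^d\times\mathbb S^n$ with the following properties. The spatial marginal of $S$ is $\mu=\theta\,\mathscr H^n|_\Gamma$, with $\Gamma$ countably $n$-rectifiable and $\theta\in\{1,2,\dots\}$. We have $\int X\cdot\nu\,dS=\int u\dv X$ for $X\in C^1_c$. Finally, $E<\infty$, and $\chi(\cdot+ze_z)\to0$ in $L^1_{loc}$ as $|z|\to\infty$.

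A \emph{potential} of the configuration is a function $f$ with $\nabla f\in L^2$, and $f\in L^{2^*}$, $2^*=\frac{2d}{d-2}$, if $d\ge3$, such that
\begin{equation}\label{GT}
\int(\dv X-\nu\cdot\nabla X\,\nu)\,dS=\int u\dv(fX)\qquad\text{for all }X\in C_c^1(\R^d;\R^d).
\end{equation}

A \emph{weak solution} is a triple $(u,S,f)$ with $u\in C([0,\infty);L^1_{loc})$, $\nabla f\in L^2((0,\infty)\times\R^d)$, and $\partial_tu=\Delta f$ in distributions, such that $(u,S)(t)$ is a configuration for $t$ in a set $\cT\ni0$ of full measure, $f(t)$ is a potential of it for a.e.\ $t$, and
\begin{equation}\label{EI}
E(t)+\int_{t'}^tD\le E(t')\qquad\text{for all }t'<t\text{ in }\cT .
\end{equation}
We extend $E$ to $t\notin\cT$ by its limit from the left.
\end{defn}

The decay condition on $\chi$ is automatic if $\chi\in L^1$ or $\chi\in\dot H^{-1}$, because $\chi$ has a sign on each half-space. The BV solutions with energy inequality of \cite{OSW} correspond to $\mu=|\nabla u|$.

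\begin{notation}
Fix any integer $M\ge d+6$. Constants $c,C$ and those implicit in $\lesssim$, $\sim$, $O(\cdot)$ depend only on $d$ and $M$. A hypothesis $A\ll B$ means $A\le cB$ for a sufficiently small such constant. Integrals with no measure indicated are Lebesgue integrals.
\end{notation}

\begin{mainthm}\label{main}
Consider a weak solution in dimension $d\ge2$, and set
\[
\bar H:=H_0+E_0^{\frac{d+2}{d-1}}.
\]
(i) If $H_0<\infty$, then for all $t>0$,
\begin{equation}\label{HE}
H(t)\lesssim\bar H,\qquad E(t)+\int_t^\infty D\lesssim\min\Big\{E_0,\frac{\bar H}t\Big\}.
\end{equation}
(ii) Let $d\ge3$. Whether or not $H_0$ is finite, for $t>T_*:=CE_0^{3/(d-1)}$ the solution is classical, with $\Omega(t)=\{z<h(x,t)\}$ and $\mu=|\nabla u|$, and
\begin{equation}\label{reg}
tD(t)+t^{\frac n3}\|\nabla h(t)\|_\infty^2+\sum_{j=0}^Mt^{\frac{2j}3}\|\nabla^{j+1}h(t)\|_2^2\lesssim E(t/2).
\end{equation}
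If $H_0<\infty$, then for $t>T_*$,
\begin{equation}\label{Dh}
D(t)\lesssim\frac{\bar H}{t^2},\qquad\|h(t)\|_\infty+t^{1/3}\|\nabla h(t)\|_\infty\lesssim\frac{\bar H^{1/2}}{t^{d/6}},
\end{equation}
and for every $\alpha>0$ there is $C_\alpha=C(d,\alpha)$ such that for all $t>0$,
\begin{equation}\label{sharp}
\max\{H(t),\,4\mathrm e\,tE(t)\}\le(1+\alpha)H_0+C_\alpha E_0^{\frac{d+2}{d-1}}.
\end{equation}
(iii) Let $d=2$ and $H_0<\infty$. If the solution is a smooth graph as in \cite{COW}, with arbitrary slope and arbitrary $E_0^2D_0$, then \eqref{Dh} holds for $t\gg\bar H^{3/4}$.
\end{mainthm}

\begin{rem}
The hypotheses of \cite{COW} imply $E_0^4\ll H_0$ (see Section 5 there), so $\bar H\sim H_0$ in their setting. As in \cite{COW,OSW,SWW}, the theorem concerns any given solution. We do not construct weak solutions for large data.
\end{rem}

\subsection{Optimality}
Let $d\ge3$ and $h(0)=\eps\bar h$, where the Fourier transform of $\bar h$ is smooth and supported close to $\{|k|^3=1/4\}$. For small $\eps$, alternating Lemmas \ref{l:class} and \ref{l:eps} gives a global classical solution. On $[0,1]$, the function $h/\eps$ tends to the solution of $h_t+2|\nabla|^3h=0$ as $\eps\to0$. To leading order, $E=\frac12\|\nabla h\|_2^2$ and $H_0=\frac12\||\nabla|^{-1/2}h(0)\|_2^2$, while $E_0^{(d+2)/(d-1)}=o(H_0)$. Hence $E(1)/H_0$ comes arbitrarily close to $\max_k|k|^3\mathrm e^{-4|k|^3}=1/(4\mathrm e)$. By scaling, at any prescribed time the constant $4\mathrm e$ is sharp, and the rates in \eqref{HE} and \eqref{Dh} are attained.

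The analogue of (ii) in $d=2$ is obstructed by distant islands, as observed heuristically in \cite{OSW}. Add the disc $B_r((0,\Lambda))$ to the lower half-plane and remove its mirror image, where $r\ll1$ and $\log(\Lambda/r)=r^{-4}$. Then $E_0\sim r$ and $H_0\lesssim1$. A logarithmic cutoff $\phi$ between $B_r((0,\Lambda))$ and $B_{\Lambda/2}((0,\Lambda))$ has $\|\nabla\phi\|_2\sim r^2$. Any weak solution therefore satisfies
\[
\int u(t)\phi\ge\pi r^2-Cr^2(tE_0)^{1/2}>0\qquad\text{for }t\ll1/r.
\]
A graph with $E+H\lesssim1$ has height $\lesssim1$. So the solution is not a graph before time $c/r$, although $\bar H\lesssim1$.

\subsection{Previous results}
The relaxation method based on $H$, $E$, and $D$ comes from Brezis \cite{B} and Otto and Westdickenberg \cite{OW}. After \cite{COW}, Shi, Westdickenberg, and Westdickenberg \cite{SWW} obtained the constant $1/(4\mathrm e)$ in $d=2$, for small $E_0^2D_0$ and an intrinsic distance. Our ODE argument for \eqref{sharp} is a variant of theirs.

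The closest result is that of Otto, Schubert, and Westdickenberg \cite{OSW}. In $d=3$, for large data with $\chi_0\in L^1$, they prove that the interface is a graph after a time of order $E_0^{3/2}$ and that $E$ decays like $t^{-4/3}$. They assume that the solution continues smoothly from a graph of small slope, and they point out that $d\ge4$ needs another approach. Part (ii) gives the graph time in all $d\ge3$ and proves the regularity instead of assuming it. For $d\ge3$ the condition $\chi_0\in L^1$ is stronger than $H_0<\infty$, and we do not pursue the faster rate that it allows. Fusco, Julin, and Morini \cite{FJM} recently proved eventual regularity for flat flows converging to a ball in the three-dimensional torus. We know of no earlier result on large-data relaxation to a plane for $d\ne3$.

We compare weak and classical solutions by the relative energy that Fischer, Hensel, Laux, and Simon \cite{FHLS} used to prove weak-strong uniqueness for $d\le3$. Both \cite{FHLS} and \cite{OSW} reduce to a graph at times of moderate dissipation. We show instead that the uncontrolled part of the interface has small area and small capacity. The tool is the monotonicity formula \cite{All}, in the form with an ambient potential due to Sch\"atzle \cite{S}. This gives a smoothing estimate relative to any nearly flat classical solution. Iterating it with ever better comparison solutions, in the spirit of Nash and Moser, drives the relative energy to zero in finite time.

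\subsection{Organization}
Section \ref{S2} introduces the relative quantities. Section \ref{S3} contains the estimates at fixed time, and Section \ref{S4} those along the flow. Section \ref{S5} proves Theorem \ref{main}. The appendix constructs the comparison solutions. Standard facts on BV functions can be found in \cite{AFP,EG}.

\section{Preliminaries}\label{S2}

A \emph{reference function} is a function $v:\R^n\to\R$ with $\|\nabla v\|_{H^M}\le\delta\ll1$. For $v=0$ we take $\delta=0$. Functions of $x$ are regarded as functions on $\R^d$. Set
\[
s=z-v(x),\quad J=|\nabla s|,\quad\xi=\nabla s/J,\quad\kappa=\dv\xi,\quad w=u-\one_{s<0}.
\]
Fix a smooth odd function $\beta$ with $0\le\beta'\le1$, $\beta'=1$ on $[-1,1]$, and $\beta'=0$ outside $[-2,2]$. We write $\beta,\beta'$ for $\beta(s),\beta'(s)$. For a configuration, define
\[
\cE=\int(1-\nu\cdot\xi)\,dS,\qquad\cH=\|w\|_{\dot H^{-1}}^2,\qquad\omega=\cE+\int|w\beta| .
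\]
For $v=0$ we have $\cE=E$ and $\cH=H$. The divergence theorem reads
\begin{equation}\label{div}
\int X\cdot\nu\,dS=\int_{\R^n}X(x,v(x))\cdot J\xi\,dx+\int w\dv X .
\end{equation}
We denote by $\eta_R$ a standard cutoff at radius $R$. Note that $\|\phi\nabla\eta_R\|_2\to0$ as $R\to\infty$ if $\phi\in L^{2^*}$. We fix $\gamma=1/(6d)$ and an even mollifier $\varrho_r$ supported in $B_r\subset\R^n$.

\paragraph{Projection and slices.}
Let $\pi(x,z)=x$ and $m=\pi_\#((1-\nu\cdot\xi)S)$. Testing \eqref{div} with $\phi(x)e_z$, cut off between $|z|=R$ and $|z|=R+1$, gives $\pi_\#\mu=dx+\pi_\#((1-\nu_z)S)$. Hence $\cE\lesssim E+\delta^2$. Distinguishing $\nu_z\ge1/2$ and $\nu_z<1/2$, we also find
\begin{equation}\label{proj}
1\le2\nu_z+12(1-\nu\cdot\xi),\qquad\pi_\#(\nu_zS)=dx,\qquad\pi_\#\mu\le2\,dx+12m .
\end{equation}
For a.e.\ $x$, the slice $u(x,\cdot)$ passes from $1$ to $0$ in finitely many jumps. Let $U$ be the set of $x$ with more than one jump. Such slices contain an upward jump, so
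\[
|U|\le\int(\nu_z)_-\,dS\lesssim\cE .
\]
Put $a(x)=\int|w|\,dz$ and $b(x)=\int w\,dz$. For $x\notin U$ the slice is $\one_{s<b(x)}$, and $a=|b|$. With $\Psi(y)=\min\{y^2,|y|\}$, we have $\Psi(a)\lesssim\int|w\beta|\,dz\lesssim\Psi(a)+\one_U$. Thus
\begin{equation}\label{om}
\omega\sim\cE+\int\Psi(a)\,dx,\qquad\int|w\phi|\lesssim\omega^{1/2}\|\phi\|_2+\omega\|\phi\|_\infty\quad\text{for }\phi=\phi(x).
\end{equation}

We say that a measure on $\R^n$ has \emph{size} $\lambda$ if it is the sum of a function with squared $L^2$ norm $\lesssim\lambda$ and a measure of total variation $\lesssim\lambda$. A function $\phi$ has size $\lambda$ exactly when $\int\Psi(\phi)\lesssim\lambda$.

The measure $\sigma=\pi_\#(|\nu-\xi|S)$ has size $\cE$. Indeed, on the set where $m$ is absolutely continuous with density at most $1$, Cauchy--Schwarz and \eqref{proj} give $\sigma\lesssim(dm/dx)^{1/2}dx$. On the complement, $\sigma\lesssim m$.

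Let $\hat u(x,s)=u(x,s+v(x))$. Since $|\nu'+\nu_z\nabla v|\lesssim|\nu-\xi|$, we have $\pi_\#|\nabla_x\hat u|\lesssim\sigma$. Apply the usual potential estimate to each $\hat u(\cdot,s)$ and integrate in $s$. For $r\le1$ and a.e.\ $x$ this gives
\begin{equation}\label{poin}
r^{-n}\int_{B_r(x)}\|\hat u(x,\cdot)-\hat u(y,\cdot)\|_{L^1(\R)}\,dy\lesssim(K*\sigma)(x),\qquad K=|x|^{1-n}\one_{|x|<1}.
\end{equation}
Here $K\in L^1\cap L^{1+1/d}$. In particular, convolution with $K$ preserves size.

\paragraph{Relative dissipation for $d\ge3$.}
Let $g\in L^{2^*}$ be the two-sided harmonic extension of $\kappa$ from $\{s=0\}$. Define $V(x)$ by
\[
-\int\nabla g\cdot\nabla\phi=\int V(x)\,\phi(x,v(x))\,dx .
\]
By Lemma \ref{l:class}, the restrictions of $g$ to $\{\pm s>0\}$ have extensions $g_\pm$ to $\R^d$ with
\begin{equation}\label{gb}
\|g_\pm\|_{W^{3,\infty}}+\|\nabla g_\pm\|_2+\|V\|_{H^2\cap W^{2,\infty}}\lesssim\delta .
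\end{equation}
The difference $\psi=g_--g_+$ vanishes on $\{s=0\}$, so
\begin{equation}\label{psi}
\nabla\psi=-V\xi/J+O(\delta|\beta|).
\end{equation}
For a potential $f$, set
\[
F=f-g,\qquad G=\nabla f-u\nabla g_--(1-u)\nabla g_+=\nabla F-w\nabla\psi,\qquad\cD=\int|G|^2 .
\]
If $\omega\le1$, then $\|w\nabla\psi\|_{L^2\cap L^\infty}\lesssim\delta$ by \eqref{om} and \eqref{psi}. We have $|F|\lesssim|p|^{1-d}*|\nabla F|$, and this kernel lies in $L^1+L^2$ because $d\ge3$. With $F_1=|p|^{1-d}*|G|$, it follows that
\begin{equation}\label{F1}
|\nabla f|\lesssim|G|+\delta,\qquad|f|+|F|\lesssim F_1+\delta,\qquad\|F_1\|_{2^*}\lesssim\cD^{1/2}.
\end{equation}

\section{Algebraic lemmas}\label{S3}

Throughout this section we fix a configuration and a reference function. The first three lemmas do not involve the potential.

\begin{lemma}\label{l:vol}
If $\cE+\cH\ll1$, then $\omega\lesssim\cE+\cH$. If $\omega\ll1$, then
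\begin{equation}\label{high}
\int\min\{a^3,a\}\,dx+\int_Ua\,dx+\int|w|\beta^2\lesssim\omega^{1+2\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde b=\int w\beta'\,dz$. Testing $w$ with $(\varrho_1*\phi)(x)\beta'$ gives $\|\varrho_1*\tilde b\|_2^2\lesssim\cH$. By \eqref{poin}, $|\tilde b-\varrho_1*\tilde b|\lesssim K*\sigma$. Off $U$ we have $|\tilde b|=|\beta(b)|\ge\min\{a,1\}$. Hence $\min\{a,1\}$ has size $\cE+\cH$. By \eqref{om} it also has size $\omega$.

Under either hypothesis, $\{a\le1\}$ therefore fills at least half of every unit ball. Averaging $a(x)\le a(y)+\|\hat u(x,\cdot)-\hat u(y,\cdot)\|_1$ over this part of $B_1(x)$ yields
\[
a\lesssim K*(\min\{a,1\}+\sigma).
\]
Together with \eqref{om}, this proves the first claim.

For the second, let $q=1+1/d$. Young's inequality gives $a\le a_1+a_2$ with $a_i\ge0$ and $\|a_1\|_{2q}^2+\|a_2\|_q\lesssim\omega$. Since $\min\{a^3,a\}\le\Psi(a)^q\lesssim a_1^{2q}+a_2^q$, the first integral in \eqref{high} is $\lesssim\omega^q$. For $\lambda\in(0,1]$ we have $a\le\lambda+\lambda^{-2}\min\{a^3,a\}$, so the second is $\lesssim\lambda\omega+\lambda^{-2}\omega^q$. Take $\lambda=\omega^{2\gamma}$. The third integral is controlled by the first two, slice by slice.
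\end{proof}

\begin{lemma}\label{l:lip}
If $\omega\ll1$, there is a function $\ell:\R^n\to[-1,1]$ with $|\nabla\ell|\lesssim1$ and
\[
\|\ell\|_{H^1}^2+\mu(\{s\ne\ell(x)\})+\int\beta^2\,d\mu\lesssim\omega .
\]
\end{lemma}
\begin{proof}
We use Lipschitz truncation. Let $A$ be the set of Lebesgue points $x\notin U$ of $\tilde b$ at which $a$ and the maximal function of $\sigma$ are at most $1$. The weak $(1,1)$ and $(2,2)$ bounds give $|A^c|\lesssim\omega$. Since $|\nabla\tilde b|\lesssim\sigma$, the function $b=\tilde b$ is $C$-Lipschitz on $A$. Let $\ell$ be a $C$-Lipschitz extension with $|\ell|\le1$. Almost everywhere on $A$ we have $|\nabla\ell|\lesssim\min\{1,d\sigma/dx\}$ and $|\ell|=\min\{a,1\}$. Hence $\|\ell\|_{H^1}^2\lesssim\omega$.

Let $\Sigma=\{x\in A,\ s=\ell(x)\}$. By slicing, the restriction of $-\partial_zu$ to $\Sigma$ projects to $\one_Adx$. So \eqref{proj} gives $\mu(\Sigma^c)\le2|A^c|+12\cE$. Finally, $\int\beta^2d\mu\lesssim\mu(\Sigma^c)+\int\ell^2\,d\pi_\#\mu\lesssim\omega$.
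\end{proof}

A correction of the reference function makes $\cH$ much smaller than $\cE$.

\begin{lemma}\label{l:restart}
Let $d\ge3$, $0<r\le1$, and $\cE\ll r^n$. Then $v^*=v+\varrho_r*b$ satisfies
\[
\|\nabla v^*-\nabla v\|_{H^M}\lesssim r^{-M}\cE^{1/2}.
\]
If $v^*$ is again a reference function, then the squared distance to it obeys
\[
\cH^*\lesssim r^3\cE+\cE^{1+\gamma},
\]
and the relative energy obeys $\cE^*\lesssim\cE$. Finiteness of $\omega$ or $\cH$ is not required.
\end{lemma}
\begin{proof}
We have $b\in BV_{loc}$ and $|\nabla b|\lesssim\sigma$. So $\nabla b=P_1+P_2$ with $\|P_1\|_2^2+|P_2|(\R^n)\lesssim\cE$. Therefore
\[
\|\varrho_r*\nabla b\|_{H^j}\lesssim r^{-j}(\cE^{1/2}+r^{-n/2}\cE)\lesssim r^{-j}\cE^{1/2},\qquad\|\varrho_r*\nabla b\|_\infty\lesssim1 .
\]
This gives the first claim and, by \eqref{proj}, $\cE^*\lesssim\cE$.

Stars refer to $v^*$. By \eqref{poin}, $b^*=b-\varrho_r*b$ obeys $|b^*|\lesssim K*\sigma$. For $y\notin U$,
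\[
a^*(x)\le\|\hat u(x,\cdot)-\hat u(y,\cdot)\|_1+|b(y)-\varrho_r*b(x)|\le2\|\hat u(x,\cdot)-\hat u(y,\cdot)\|_1+|b^*(x)| .
\]
Averaging over $B_1(x)\setminus U$ gives $a^*\lesssim K*\sigma$, so $\omega^*\lesssim\cE$.

Let $A=U\cup\{a^*>1\}$. By \eqref{high}, $\int_Aa^*\lesssim\cE$. Take $\phi\in C_c^\infty$ with $\|\nabla\phi\|_2\le1$. Its trace $\phi_0(x)=\phi(x,v^*(x))$ has $\|\phi_0\|_{\dot H^{1/2}}\lesssim1$. We use Sobolev's inequality over $A$, and Cauchy--Schwarz along vertical segments over $A^c$:
\[
\Big|\int w^*\phi-\int_{A^c}b^*\phi_0\,dx\Big|\lesssim\cE^{\frac12+\frac1d}+\Big(\int_{A^c}(a^*)^3dx\Big)^{1/2}\lesssim\cE^{\frac12+\gamma}.
\]
It remains to bound $b^*\one_{A^c}$ in $\dot H^{-1/2}$. We have $b^*=\Lambda_r*\nabla b$ with $\Lambda_r(y)=\int_0^1y\,\varrho_{\tau r}(y)\,d\tau/\tau$. This kernel is odd, is supported in $B_r$, and has $L^1$ norm at most $r$. Thus $|\hat\Lambda_r(k)|\lesssim\min\{r,r^2|k|\}\le r^{3/2}|k|^{1/2}$, and $\|\Lambda_r*P_1\|_{\dot H^{-1/2}}^2\lesssim r^3\cE$. The remainder is
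\[
b^*\one_{A^c}-\Lambda_r*P_1=\Lambda_r*P_2-b^*\one_A .
\]
The left side has $L^2$ norm $\lesssim\cE^{1/2}$, and the right side has $L^1$ norm $\lesssim\cE$. Its norm in $L^{2n/(n+1)}\subset\dot H^{-1/2}$ is therefore $\lesssim\cE^{\frac12+\frac1{2n}}$.
\end{proof}

Now let $f$ be a potential. Equation \eqref{GT} does not see orientation, and so naturally controls only
\[
\cE_{\rm tilt}=\int_{|s|<1}\big(1-(\nu\cdot\xi)^2\big)\,dS .
\]
To pass to $\cE$, we fix a small dimensional constant $\eps$ in the next proof, and take $\delta$ and $\omega$ small depending on it. Call $p\in\R^d$ \emph{good} if
\[
N(p,\rho):=\rho^{-n}\int_{B_\rho(p)}\big(|f|+\rho|\nabla f|\big)\le\eps\rho^{1/d}\qquad\text{for all }\rho\in(0,1],
\]
and \emph{bad} otherwise.

\begin{lemma}\label{l:good}
Let $\omega\ll1$.

(a) For $\mu$-a.e.\ good $p$, we have $|s(p)|<1/4$ and $\mu(B_\rho(p))\sim\rho^n$ for $\rho\le1$.

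(b) We have $\int_{\rm good}(1-\nu\cdot\xi)\,dS\lesssim\cE_{\rm tilt}$.

(c) If $d\ge3$ and $\cD\le1$, the bad points are covered by balls of radii $\rho_i\le5$ with $\sum\rho_i^{d-2}\lesssim\cD$, and $\mu({\rm bad})\lesssim\cD^{\frac{d-1}{d-2}}$.
\end{lemma}
\begin{proof}
Choose a smooth nonincreasing $\zeta\ge0$ on $[0,\infty)$, constant near $0$ and supported in $[0,1]$, with $\zeta'<0$ on $[\frac12,\frac34]$ and $\int_{\R^n}\zeta(|x|)\,dx=1$. Let $y$ denote position relative to $p$, and put $\Theta(p,\rho)=\rho^{-n}\int\zeta(|y|/\rho)\,d\mu$. Testing \eqref{GT} with $\zeta(|y|/\rho)y$ gives
\begin{equation}\label{mono}
\rho\,\partial_\rho\Theta=\rho^{-n}\int|\zeta'(|y|/\rho)|\,\frac{(\nu\cdot y)^2}{\rho|y|}\,dS+O(N(p,\rho)).
\end{equation}
Using $\zeta(|y|)\xi$ in \eqref{div} gives $\Theta(p,1)\le1+C(\delta+\omega^{1/2})\le1+\eps$. Also $\Theta(p,0+)=\theta(p)\ge1$ for $\mu$-a.e.\ $p$. Integrating \eqref{mono}, we find for $\mu$-a.e.\ good $p$ that
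\begin{equation}\label{dens}
\theta(p)=1,\qquad\Theta(p,\rho)=1+O(\eps)\ \ (\rho\le1),\qquad\int_{|y|<1/2}\frac{(\nu\cdot y)^2}{|y|^{n+2}}\,dS=O(\eps),
\end{equation}
with constants independent of $\eps$. For $\rho\ge1/2$, the bound $\mu(B_\rho(p))\lesssim\rho^n$ holds at every $p$ by \eqref{proj}. This proves the density bounds in (a). Applying them with $\rho=\min\{|s(p)|,1\}/4$ and using $\int\beta^2d\mu\lesssim\omega$ gives $|s(p)|\lesssim\omega^{1/(n+2)}$.

(b) By Vitali's covering lemma and the upper density bound, all good points outside a set of $\mu$-measure $\lesssim\cE_{\rm tilt}/\eps$ satisfy \eqref{dens} and
\[
\int_{B_\rho(p)}\big(1-(\nu\cdot\xi)^2\big)\,dS\le\eps\rho^n\qquad\text{for all }\rho\le1/2.
\]
For such $p$, the functions $u_\rho(y)=u(p+\rho y)$, $\rho\le1/2$, obey
\[
|\nabla u_\rho|(B_1)\le C,\qquad|\nabla_xu_\rho|(B_1)+|y\cdot\nabla u_\rho|(B_1)\le C\eps^{1/2},
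\]
with $C$ independent of $\eps$. The only indicator functions on $B_1$ for which the last two terms vanish are $0$, $1$, $\one_{z<0}$, and $\one_{z>0}$. By compactness in $BV$, for small $\eps$ each $u_\rho$ is as close as we wish in $L^1(B_1)$ to one of these four. For $\rho=1/2$ it is $\one_{z<0}$, because $\omega$, $\delta$, and $s(p)$ are small. By continuity in $\rho$, it is $\one_{z<0}$ for all $\rho\le1/2$.

Let $\rho\to0$. Up to an $\mathscr H^n$-null set, $p$ lies in the reduced boundary, and its outer normal has vertical component greater than $1/2$. Since $\theta(p)=1$, this unit vector is the mean of $\nu$ under $S$ over $p$, so $\nu$ equals it. Thus $\nu\cdot\xi\ge0$ and $1-\nu\cdot\xi\le1-(\nu\cdot\xi)^2$ at these points. This proves (b), and $\eps$ is now fixed.

(c) For bad $p$, let $\rho$ be the supremum of the radii that violate the definition. Define $\tau$ by $\int_{B_\rho(p)}(|G|^2+F_1^{2^*})=\tau\rho^{d-2}$. By \eqref{F1} and H\"older's inequality,
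\[
\eps\rho^{1/d}\le N(p,\rho)\lesssim\delta\rho+\tau^{1/2^*}\rho^{2/d}+\tau^{1/2}\rho .
\]
Hence $\tau\gtrsim1$. Integrating \eqref{mono} over radii between $\rho$ and $1$ gives $\mu(B_{5\rho}(p))\lesssim\rho^{d-1}$. Since $\int(|G|^2+F_1^{2^*})\lesssim\cD$, Vitali's lemma gives the cover. Moreover, $\mu({\rm bad})\lesssim\sum\rho_i^{d-1}\lesssim\cD^{(d-1)/(d-2)}$.
\end{proof}

The next two lemmas replace convexity of the energy. Brackets denote the pairing of $\dot H^{-1}$ and $\dot H^1$.

\begin{lemma}\label{l:coer}
If $d\ge3$, $\omega\ll1$, and $\cH<\infty$, then
\[
\langle w,F\rangle\ge c\,\cE-C\delta\omega-C\omega^\gamma(\omega+\cD).
\]
\end{lemma}
\begin{proof}
Test \eqref{GT} with $\eta_R\beta e_z$. Since $\beta$ vanishes on $\{s=0\}$, we may replace $u$ by $w$ on the right. The terms containing $\nabla\eta_R$ tend to zero, because $\beta,\nu'\in L^2(S)$, $w\beta\in L^2$, and $f\in L^{2^*}$. Thus
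\[
\int\eta_R\beta'\big(1-J\nu_z\,\nu\cdot\xi\big)\,dS=\int\eta_Rw\beta'f+\int w\beta\,\partial_zf+o(1).
\]
The field $\tau=Je_z-\xi$ satisfies $\tau\cdot\xi=0$, $|\tau|=|\nabla v|$, and $\dv\tau=-\kappa$. Moreover,
\[
1-J\nu_z\,\nu\cdot\xi=1-(\nu\cdot\xi)^2-\nu\cdot\tau+(\nu\cdot\tau)(1-\nu\cdot\xi).
\]
By \eqref{div} and \eqref{om}, $\int\eta_R\beta'\,\nu\cdot\tau\,dS\to-\int w\beta'\kappa$. Hence
\[
\lim_{R\to\infty}\int\eta_Rw\beta'(f-\kappa)\ge\cE_{\rm tilt}-C\delta\cE-\int|w\beta||\nabla f| .
\]
By \eqref{F1} and \eqref{high}, the last integral is $\lesssim\delta\omega+\omega^{1/2+\gamma}\cD^{1/2}$.

Now write $F=\beta'(f-\kappa)+\beta'(\kappa-g)+(1-\beta')F$. We have $|\kappa-g|\lesssim\delta|\beta|$, and the set $\{w\neq0,|s|>1\}$ has volume at most $\omega$. By \eqref{F1}, the last two terms contribute $O(\delta\omega+\omega^{1/2+1/d}\cD^{1/2})$ to $\langle w,F\rangle=\lim\int\eta_RwF$. Therefore
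\[
\langle w,F\rangle\ge\cE_{\rm tilt}-C\delta\omega-C\omega^\gamma(\omega+\cD).
\]
Finally, $\cE\lesssim\cE_{\rm tilt}+\omega^\gamma\cD$. If $\cD\le\omega^{1/2}$, this follows from Lemma \ref{l:good}(b),(c). Otherwise $\cE\le\omega\le\omega^{1/2}\cD$.
\end{proof}

\begin{lemma}\label{l:flat}
Let $d\ge2$ and $Y:=E+H\ll1$. Then
\[
\langle\chi,f\rangle\ge cE-CY^\gamma(Y+D).
\]
\end{lemma}
\begin{proof}
Take $v=0$, so that $\omega\lesssim Y$. For $d\ge3$ the claim follows from Lemma \ref{l:coer}. Let $d=2$. If $D>Y^{1/2}$, then $E+|\langle\chi,f\rangle|\le Y+(YD)^{1/2}\le2Y^{1/4}D$. So we may assume $Y+D\ll1$.

\emph{Near the axis.} Let $Q_j=(j-1,j+1)\times(-5,5)$. Let $\phi_j\in C_c^\infty(Q_j)$ be translates of one function, with $\int\phi_j(x,0)\,dx=1$. Then $\int u\,\partial_z\phi_j=1+O(H^{1/2})$. Test \eqref{GT} with $\phi_je_z$ and use Poincar\'e's inequality. This bounds the squared mean of $f$ on $Q_j$ by $Cm((j-1,j+1))+C\int_{Q_j}|\nabla f|^2$. Summing over $j\in\mathbb Z$,
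\begin{equation}\label{strip}
\|f\|_{H^1(\{|z|<5\})}^2\lesssim E+D .
\end{equation}
Since $H^1\subset L^4$, we get $N(p,\rho)\lesssim\rho^{1/2}(E+D)^{1/2}$ whenever $|z|\le4$. These points are thus good. By Lemma \ref{l:good}(a), $\mu$ vanishes on $\{1/4<|z|<4\}$, and so does $\chi$, because $\omega<\infty$.

The product $\chi f$ is integrable. On $\{|z|<1\}$ this follows from $\int\min\{a,1\}^2dx<\infty$ and \eqref{strip}. For the rest, test $\chi\in\dot H^{-1}$ with $|f|\operatorname{sgn}z$ times a cutoff in $z$ that is $0$ for $|z|\le1$ and $1$ for $|z|\ge2$. This is justified by truncating $f$, using logarithmic cutoffs at infinity, and applying Fatou's lemma. The same approximation then gives $\langle\chi,f\rangle=\int\chi f$.

Testing \eqref{GT} with $ze_z$, cut off in $\{1<|z|<4\}$ and at large $|x|$, and using \eqref{high}, we obtain
\begin{equation}\label{near}
\cE_{\rm tilt}=\int_{|z|<1}\chi(f+z\partial_zf)=\int_{|z|<1}\chi f+O(\omega^{1/2+\gamma}D^{1/2}).
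\end{equation}

\emph{Islands.} Let $\Sigma=\spt\mu\cap\{|z|>1\}$. By Lemma \ref{l:lip}, $\mu(\Sigma)\lesssim\omega$. Since $f\in H^1_{loc}$, the quantity $\rho^{-1/2}N(p,\rho)$ is locally bounded. So \eqref{mono} gives $\Theta(p,\rho)\ge1-C'\rho^{1/2}$, with $C'$ locally uniform, for $\mu$-a.e.\ $p$. By continuity this holds on all of $\spt\mu$. Hence $\mathscr H^1(\Sigma)\lesssim\mu(\Sigma)\lesssim\omega$.

Consequently there are arbitrarily large $R$ for which the boundary of $Q=(-R,R)\times(2,R)$ misses $\Sigma$. As $u$ is locally constant off $\spt\mu$, we have $\chi=0$ near $\partial Q$. For the same reason, $\chi$ vanishes in $Q$ outside $I_1\times I_2$, where $I_1,I_2$ are the coordinate projections of $\Sigma\cap Q$. These are compact sets of length $\lesssim\omega$. Choose smooth $\alpha_i$ with $\alpha_i'=1$ near $I_i$ and $|\alpha_i|\lesssim\omega$. Choose $X\in C_c^1(Q)$ equal to $(\alpha_1(x),\alpha_2(z))$ near $I_1\times I_2$. Then \eqref{GT} reads $\mu(Q)=\int_Q\chi(2f+X\cdot\nabla f)$. Letting $R\to\infty$ and arguing in the same way below the axis,
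\begin{equation}\label{far}
\mu(\Sigma)=2\int_{|z|>1}\chi f+O(\omega^{3/2}D^{1/2}).
\end{equation}
Lemma \ref{l:good}(b) gives $E\lesssim\cE_{\rm tilt}+\mu(\Sigma)$. The claim follows from \eqref{near} and \eqref{far}.
\end{proof}

Our last algebraic lemma concerns graphs.

\begin{lemma}\label{l:height}
If $\Omega=\{z<h(x)\}$ and $|\nabla h|\le\vartheta\le1$, then $\|h\|_\infty^{d+2}\lesssim\vartheta^dH$ and $\int|h|^3dx\lesssim\vartheta H$.
\end{lemma}
\begin{proof}
Write $\chi=\dv P$ with $\|P\|_2^2=H$. Given $x$ with $h(x)\ne0$, let $\rho=|h(x)|/(2\vartheta)$. On $B_\rho(x)$ the function $h$ has one sign and is comparable to $h(x)$. Testing $\chi$ with a bump function on $B_\rho((x,0))$ gives
\[
h(x)^2\rho^d\lesssim\int_{B_\rho((x,0))}|P|^2 .
\]
This is the first claim. Also $\int_{B_{5\rho}(x)}|h|^3\lesssim\vartheta h(x)^2\rho^d$, so Vitali's lemma gives the second.
\end{proof}

\section{Differential lemmas}\label{S4}

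In this section $d\ge3$ and $t_0\in\cT\cap[0,1)$. We compare a weak solution with a classical solution $v$ on $[t_0,1]$ from Lemma \ref{l:class}, so that $v_t=V$. We assume
\begin{equation}\label{stand}
\delta:=\sup_t\|\nabla v(t)\|_{H^M}\ll1,\qquad E(t_0)+\cH(t_0)\ll1 .
\end{equation}
Since $\partial_tw=\Delta F$, the function $\cH$ is absolutely continuous and
\begin{equation}\label{dH}
\frac{d\cH}{dt}=-2\langle w,F\rangle .
\end{equation}
By \eqref{EI} and \eqref{gb}, $\cE+\cH\lesssim\cH(t_0)+E(t_0)+\delta^2$ on $[t_0,1]$. Thus Lemma \ref{l:vol} gives $\omega\lesssim\cE+\cH\ll1$ throughout. Differential inequalities are understood in integrated form between times in $\cT$.

The gradients of $f$ and $g$ jump on different surfaces. This produces an error term on the region between them, for which Cauchy--Schwarz is too crude. We estimate it by using that $f$ is harmonic in each phase.

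\begin{lemma}\label{l:layer}
For a.e.\ $t$ and every $Z:\R^n\to\R^d$ with $\|Z\|_{L^2\cap W^{1,\infty}}\lesssim\delta$,
\[
\Big|\int wZ\cdot G\Big|\lesssim\delta(\omega+\cD).
\]
\end{lemma}
\begin{proof}
By \eqref{om}, $\|wZ\|_2\lesssim\delta$, so we may assume $\cD\le1$. We treat the integral over $\{s>0\}$. The other half is the same, with $1-u$, $g_+$, and negative parts in place of $u$, $g_-$, and positive parts.

\emph{Step 1: harmonicity.} Let $t$ be a Lebesgue point of $\tau\mapsto\nabla f(\tau)\in L^2$. Then
\begin{equation}\label{harm}
\int\nabla f\cdot\nabla\phi=0\qquad\text{for all }\phi\in H^1(\R^d)\text{ that vanish a.e.\ on one of the two phases.}
\end{equation}
Indeed, it suffices to consider $\phi\ge0$ with compact support. The function $\tau\mapsto\int u(\tau)\phi$ then has an extremum at $t$, where its derivative is $-\int\nabla f\cdot\nabla\phi$.

\emph{Step 2: a test function.} With $\ell$ from Lemma \ref{l:lip}, let $q=\beta_+-\ell_+\beta'$. Then $|q|+|\nabla q|\lesssim1$ and $\mu(\{q\ne0\})\lesssim\omega$. For $\mu$-a.e.\ good $p$ with $q(p)\ne0$, the ball of radius $\rho=c|q(p)|$ about $p$ lies in $\{q\neq0\}$ and has $\mu$-measure $\gtrsim\rho^n$. By Vitali's lemma these points are covered by balls with $\sum\rho_j^n\lesssim\omega$, and $|q|\lesssim\rho_j$ on the doubled balls. Add the balls from Lemma \ref{l:good}(c).

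For each ball let $\zeta_j$ be a standard cutoff, equal to $1$ on the ball and supported in its double. Then $\|q\zeta_j\|_{H^1}^2\lesssim\rho_j^d$ for the first family, and $\|q\zeta_j\|_{H^1}^2\lesssim\rho_j^{d-2}$ for the second. Let $\zeta^k=\max_{j\le k}\zeta_j$ and $\zeta=\sup_j\zeta_j$. We have $\|q\zeta^k\|_{H^1}^2\lesssim\omega+\cD$, so $q\zeta^k\rightharpoonup q\zeta$ in $H^1$. Put
\[
\varphi=\ell_+\beta'+q\zeta,\qquad\Phi=uq(1-\zeta)=u(\beta_+-\varphi).
\]
In the product rule for $uq(1-\zeta^k)$, the jump term $q(1-\zeta^k)\nabla u$ tends to zero in total variation, because the balls cover $\mu$-almost all of $\{q\ne0\}$. Therefore
\begin{equation}\label{Phi}
\nabla\Phi=u\nabla(\beta_+-\varphi),\qquad\|\varphi\|_{H^1}^2+\|\Phi\|_2^2\lesssim\omega+\cD .
\end{equation}

\emph{Step 3: conclusion.} Let $\alpha=Z\cdot\xi/J$, $\mathsf B=(Z\otimes\xi-\xi\otimes Z)/J$, and $\mathsf A=\alpha\,\mathrm{Id}+\mathsf B$. Then $\mathsf A\nabla s=Z$, $|\mathsf A|\lesssim|Z|$, and $|\nabla\mathsf A|\lesssim\delta$. Since $wZ\in L^2$, \eqref{Phi} shows that $\mathsf A\Phi\in H^1$. Its row-wise divergence vanishes where $u=0$ and satisfies
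\[
\dv(\mathsf A\Phi)=\nabla(\alpha\Phi)+\dv(\mathsf B\Phi)=\one_{s>0}\,wZ+O\big(\delta(|w\beta|+|\varphi|+|\nabla\varphi|)\big).
\]
Where $u=1$ we have $G=\nabla f-\nabla g_-$. As $\mathsf B$ is antisymmetric, $\dv(\mathsf B\Phi)$ is orthogonal to all gradients in $L^2$. Using \eqref{harm} and $|u\Delta g_-|\lesssim\delta|w\beta|$, we get
\[
\Big|\int G\cdot\dv(\mathsf A\Phi)\Big|=\Big|\int\alpha\Phi\,\Delta g_-\Big|\lesssim\delta\,\omega^{1/2}\|\Phi\|_2 .
\]
The last two displays and \eqref{Phi} prove the lemma.
\end{proof}

\begin{lemma}\label{l:rel}
The modified energy $\tilde\cE=\cE-\int w(g-\kappa)=\cE+O(\delta\omega)$ satisfies
\[
\frac{d\tilde\cE}{dt}\le-\cD+C\delta(\omega+\cD).
\]
\end{lemma}
\begin{proof}
By \eqref{proj} and \eqref{om}, identity \eqref{div} extends to bounded $C^1$ fields $X(x)$ whose horizontal part is in $L^2$, whose vertical part is in $L^1$, and with $\dv X\in L^2\cap L^\infty$. Taking $X=e_z-\xi$ gives
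\[
\tilde\cE=E-E_v-\int wg,\qquad E_v=\int(J-1)\,dx,\qquad\frac{dE_v}{dt}=\int\kappa V\,dx=-\int|\nabla g|^2 .
\]
By Lemma \ref{l:class}, $g$ is Lipschitz in space and time, and
\begin{equation}\label{gt}
g=\kappa+O(\delta|\beta|),\qquad g_t+V\partial_zg=\kappa_t+O(\delta|\beta|).
\end{equation}
In particular $wg$ and $wg_t$ are bounded in $L^1$. So we may test $\partial_tw=\Delta F$ with $\eta_Rg$ and let $R\to\infty$. Together with \eqref{EI}, this gives
\begin{equation}\label{r1}
\frac{d\tilde\cE}{dt}\le-\int|\nabla F|^2-\int\nabla F\cdot\nabla g-\int wg_t .
\end{equation}

Next, test \eqref{GT} with $\eta_RVe_z$, split $u=\one_{s<0}+w$, and let $R\to\infty$. With the quadratic form $Q(\nu)=-\nu_z\,\nu'\cdot\nabla V$ and the definition of $V$, we obtain
\[
\int Q(\nu)\,dS=-\int\nabla g\cdot\nabla f+\int wV\partial_zf .
\]
Let $W=\nabla_\nu Q(\xi)-Q(\xi)\xi$. For unit vectors $\nu$,
\[
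Q(\nu)-W\cdot\nu=Q(\nu-\xi)-Q(\xi)(1-\nu\cdot\xi)=O(\delta(1-\nu\cdot\xi)).
\]
The horizontal part of $W$ is $-\nabla V/J+(\nabla v\cdot\nabla V)\nabla v/J^3=\partial_t\xi'$, so $\dv W=\kappa_t$. Also $|W_z|\lesssim|\nabla v||\nabla V|$ and $W\cdot J\xi=\nabla v\cdot\nabla V/J$. Thus \eqref{div} gives
\[
\int Q(\nu)\,dS=-\int|\nabla g|^2+\int w\kappa_t+O(\delta\cE).
\]
Comparing the two expressions, we find $-\int\nabla F\cdot\nabla g=\int w(\kappa_t-V\partial_zf)+O(\delta\cE)$. By \eqref{gt}, inequality \eqref{r1} becomes
\[
\frac{d\tilde\cE}{dt}\le-\int\big(|\nabla F|^2+wV\partial_zF\big)+C\delta\omega .
\]
Since $\nabla F=G+w\nabla\psi$, the integrand equals
\[
|G|^2+w(2\nabla\psi+Ve_z)\cdot G+|w|\,\nabla\psi\cdot(\nabla\psi+Ve_z).
\]
By \eqref{psi}, the last term is $O(\delta|w\beta|)$, because its leading part $V^2J^{-2}-V^2J^{-2}$ cancels. The middle term is $wZ\cdot G+O(\delta|w\beta||G|)$ with $Z=V(e_z-2\xi/J)$. Lemma \ref{l:layer} completes the proof.
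\end{proof}

We arrive at the smoothing estimate, in which the initial relative energy enters only superlinearly.

\begin{lemma}\label{l:smooth}
Under \eqref{stand}, for all $t\in\cT\cap(t_0,1]$,
\[
\cE(t)+\cH(t)\lesssim\frac{\cH(t_0)+\cE(t_0)^{1+\gamma}}{t-t_0}.
\]
\end{lemma}
\begin{proof}
Let $Y=\tilde\cE+\cH\sim\cE+\cH$. Lemmas \ref{l:coer} and \ref{l:rel} and \eqref{dH} give $Y'+\frac12\cD\le CY$. By Gronwall's lemma,
\begin{equation}\label{stab}
Y(t)+\int_{t'}^t\cD\lesssim Y(t')\qquad\text{for }t_0\le t'\le t .
\end{equation}
Lemma \ref{l:coer} and \eqref{dH} also give $\cH'+c\,\cE\le C\cH+CY^\gamma(Y+\cD)$, after absorbing $C\delta\cE$. Gronwall's lemma and \eqref{stab} now yield
\[
\sup_{[t_0,t]}\cH+\int_{t_0}^t\cE\lesssim\cH(t_0)+Y(t_0)^{1+\gamma}\lesssim\cH(t_0)+\cE(t_0)^{1+\gamma}.
\]
Average \eqref{stab} over $t'\in(t_0,t)$ to conclude.
\end{proof}

\section{Proof of main theorem}\label{S5}

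We first show that small energy forces regularity. Only the time interval $[0,1]$ is used.

\begin{lemma}\label{l:eps}
Let $d\ge3$ and $E_0\ll1$. On $[\frac12,1]$ the weak solution is a classical graph solution $h$ with $\mu=|\nabla u|$, and $\|\nabla h(t)\|_{H^M}^2+D(t)\lesssim E_0$.
\end{lemma}
\begin{proof}
Choose $t_k\in\cT$ with $t_0=0$ and $2^{-k-3}\le t_{k+1}-t_k\le2^{-k-2}$. Then $t_k<1/2$. Start from $v_{-1}=0$. Given $v_{k-1}$, let $\cE_k$ be the energy at time $t_k$ relative to $v_{k-1}(t_k)$, so that $\cE_0=E_0$. Let $v_k$ be the classical solution on $[t_k,1]$ whose initial value is the correction $v_{k-1}(t_k)^*$ from Lemma \ref{l:restart} with $r=2^{-k}$.

As long as their smallness hypotheses hold, Lemmas \ref{l:restart}, \ref{l:class}, and \ref{l:smooth} give
\begin{align}
\sup_{[t_k,1]}\|\nabla v_k-\nabla v_{k-1}\|_{H^M}&\lesssim2^{kM}\cE_k^{1/2},\label{it1}\\
(\cE+\cH)(t)\text{ relative to }v_k&\le C_12^k\big(8^{-k}\cE_k+\cE_k^{1+\gamma}\big)\quad\text{for }t\in\cT\cap[t_{k+1},1].\label{it2}
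\end{align}
Let $\lambda_k=(2C_1)^k2^{-k(k-1)}$. This sequence decays faster than any geometric sequence. So for small $E_0$ and all $k$,
\[
(\lambda_kE_0)^\gamma\le8^{-k},\qquad\lambda_kE_0\ll2^{-kn},\qquad\sum_j2^{jM}(\lambda_jE_0)^{1/2}\lesssim E_0^{1/2}\ll1 .
\]
Suppose that $\cE_j\le\lambda_jE_0$ for $j\le k$. The last two conditions and \eqref{it1} for the earlier steps ensure the hypotheses of Lemmas \ref{l:restart} and \ref{l:class}, and then \eqref{stand}, at step $k$. The first condition and \eqref{it2} give
\[
\cE_{k+1}\le2C_14^{-k}\lambda_kE_0=\lambda_{k+1}E_0 .
\]
By induction, the construction continues for all $k$.

By \eqref{it1}, $\nabla v_k$ converges in $C([\frac12,1];H^M)$ to a limit of norm $\lesssim E_0^{1/2}$. By Lemma \ref{l:class}, $\partial_tv_k$ converges uniformly. By \eqref{it2}, $\one_{z<v_k(t)}\to u(t)$ in distributions for $t\in\cT\cap[\frac12,1]$, which fixes the additive constants. Hence $v_k$ converges to a classical solution $h$, and $u=\one_{z<h}$ on $[\frac12,1]$.

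By \eqref{it2} and Fatou's lemma, the energy relative to $h$ vanishes. Thus $\nu_z>0$ holds $S$-a.e. The graph already accounts for all of $\pi_\#(\nu_zS)=dx$, so $\mu=|\nabla u|$. Finally, for a.e.\ $t$ the function $f-g$ is harmonic and lies in $L^{2^*}$. So $f=g$, and \eqref{gb} bounds $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) From $\partial_t\chi=\Delta f$ and \eqref{EI} we get
\begin{equation}\label{crude}
H'=-2\langle\chi,f\rangle,\qquad H(t)^{1/2}\le H_0^{1/2}+(tE_0)^{1/2}.
\end{equation}
Let $\tau=\bar H^{3/(d+2)}$. For $t\ge\tau$, \eqref{crude} implies
\[
Y(t):=t^{-\frac{d+2}3}(H+tE)\lesssim(\tau/t)^{n/3}.
\]
For $t\gg\tau$ we may thus apply Lemma \ref{l:flat} on the length scale $t^{1/3}$:
\[
\langle\chi,f\rangle\ge cE-CY^\gamma\Big(\frac{H+tE}t+tD\Big).
\]
With this constant $c$, consider the Brezis-type functional $\mathcal B=H+ctE$. There is $T\sim\tau$ such that for $t\ge T$,
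\[
\mathcal B'\le-cE-ctD+CY^\gamma\Big(\frac{\mathcal B}t+tD\Big)\le C\Big(\frac\tau t\Big)^{\gamma n/3}\frac{\mathcal B}t .
\]
The coefficient has integral $\lesssim1$ over $[T,\infty)$. On $[0,T]$, \eqref{crude} gives $\mathcal B\lesssim\bar H$. Hence $\mathcal B\lesssim\bar H$ for all times. Together with \eqref{EI}, this is \eqref{HE}.

\medskip
(ii) Given $t>T_*$, pick $t'\in\cT\cap[t/2,2t/3]$ and rescale $[t',t]$ to $[0,1]$. The rescaled initial energy is $E(t')(t-t')^{-n/3}\lesssim E_0t^{-n/3}\ll1$. Lemma \ref{l:eps} and the embedding $H^M\subset L^\infty$ give the regularity and \eqref{reg}. If $H_0<\infty$, then \eqref{HE} and \eqref{reg} give the bounds on $D$ and $\nabla h$ in \eqref{Dh}. Lemma \ref{l:height} gives the bound on $h$.

We turn to \eqref{sharp}, where we may assume $E_0>0$ and $\alpha<1$. For $t>T_*$, the slope $\vartheta(t)=\|\nabla h\|_\infty\le1$ satisfies $\vartheta\lesssim(T_*/t)^{n/6}$. The function $h$ is bounded, and it lies in $L^2$ by Lemma \ref{l:vol} applied on a large scale. So we may test \eqref{GT} with $\eta_Rze_z$ and let $R\to\infty$. By Lemma \ref{l:height},
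\[
\langle\chi,f\rangle=\int\frac{|\nabla h|^2}{\sqrt{1+|\nabla h|^2}}\,dx-\int\chi z\,\partial_zf\ge(2-\vartheta^2)E-C(\vartheta HD)^{1/2}.
\]
Since $\langle\chi,f\rangle\le(HD)^{1/2}$, it follows that
\[
2E\le(1+C\vartheta^{1/2})(HD)^{1/2},\qquad H'\le-4E+C(\vartheta HD)^{1/2}.
\]
By the bounds already proved, $\int_T^\infty(\vartheta HD)^{1/2}\lesssim(T_*/T)^{n/12}\bar H$. Choose $T=C(\alpha)T_*$ so large that for $t\ge T$, with $\varkappa=1-\alpha$,
\[
H<\tilde H:=H(T)+\alpha\bar H-4\int_T^tE,\qquad D\ge4\varkappa E^2/\tilde H .
\]
Let $I=\log(\tilde H(T)/\tilde H)\ge0$. Then $I'=4E/\tilde H$, so $E\mathrm e^{\varkappa I}$ is nonincreasing by \eqref{EI}. On $[T,t]$ we therefore have $\tilde H(T)I'=4E\mathrm e^I\ge4E(t)\mathrm e^{\varkappa I(t)}$. Integration gives
\[
4(t-T)E(t)\le\tilde H(T)\,I(t)\,\mathrm e^{-\varkappa I(t)}\le\frac{\tilde H(T)}{\varkappa\mathrm e},\qquad H(t)\le\tilde H(T).
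\]
By \eqref{crude}, $H\le(1+\alpha)H_0+(1+\alpha^{-1})TE_0$ on $[0,T]$. Also $TE_0\le C_\alpha E_0^{(d+2)/(d-1)}$. This proves \eqref{sharp} for all $t$, after renaming $\alpha$.

\medskip
(iii) Let $T=C\bar H^{3/4}$ with $C$ large. By (i) there is $t_1\in[T,2T]$ with $D(t_1)\lesssim\bar H/T^2$. After rescaling to $T=1$, we have $H+E+D\ll1$ at time $t_1$. The proof of Lemma \ref{l:flat} shows that the interface avoids $\{1/4<|z|<4\}$. Being connected, it lies in $\{|z|\le1/4\}$ and consists of good points. Thus $\mu(B_\rho)\lesssim\rho$ for all balls.

For such a measure, the inequality of Meyers and Ziemer \cite{MZ} states that $\int|\phi|\,d\mu\lesssim\|\nabla\phi\|_1$ for compactly supported $\phi$. By \eqref{strip}, the curvature $f$ therefore has small $L^1$ norm on every arc of unit length. So the normal is nearly constant on each such arc. Since $E\ll1$, it is close to $e_z$. Hence $|h_x(\cdot,t_1)|\le1$ and $(E^2D)(t_1)\ll1$. Now \eqref{cow}, applied from time $t_1$ with $H(t_1)\lesssim\bar H$, gives \eqref{Dh}.
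\end{proof}

\appendix
\section{Nearly flat classical solutions}

\begin{lemma}\label{l:class}
Let $d\ge3$.

(a) Every reference function satisfies \eqref{gb}, and $V\in L^\infty$ depends continuously on $\nabla v\in H^M$.

(b) If $\|\nabla v(t_0)\|_{H^M}\ll1$ and $0\le t_0<1$, then $v_t=V$ has a solution on $[t_0,1]$ with $\nabla v\in C([t_0,1];H^M)$. Any two of these solutions, including zero and restrictions from earlier initial times, satisfy
\[
\sup_t\|\nabla v-\nabla\tilde v\|_{H^M}\lesssim\|\nabla v(t_0)-\nabla\tilde v(t_0)\|_{H^M}.
\]
With $\delta=\sup_t\|\nabla v\|_{H^M}$, we have $\|\kappa_t\|_{L^2\cap L^\infty}\lesssim\delta$ and \eqref{gt}.
\end{lemma}
\begin{proof}
(a) Let $P=\nabla v$ and $\hat g(x,s)=g(x,s+v(x))$. On each half-space, $\hat g$ solves $\Delta\hat g=\dv(B(P)\nabla\hat g)$ with boundary value $\kappa$. Here $B$ is a matrix polynomial with $B(0)=0$. The function $V$ is the jump of $e_z\cdot(\nabla\hat g-B(P)\nabla\hat g)$.

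The flat problem $\Delta\hat g=\dv Z$ with boundary value $\kappa$ satisfies
\[
\|\hat g\|_{2^*}+\|\nabla\hat g\|_{H^j}\lesssim\|\kappa\|_{H^{j+1/2}}+\|Z\|_{H^j}.
\]
Multiplication by a function in $H^M(\R^n)$ is bounded on $H^j(\R^d_\pm)$ for $j\le M$. A Neumann series therefore gives the same estimate for the perturbed operator, for $1\le j\le M$. It also gives
\[
V=-2|\nabla|\kappa+\mathcal R(P)\kappa,
\]
where $\mathcal R(0)=0$ and $\mathcal R$ is Lipschitz from a small ball of $H^M$ to the bounded operators $H^{j+1/2}\to H^{j-1/2}$. Since $\|\kappa\|_{H^{M-1}}\lesssim\delta$, we may take $j=M-2$. Sobolev embedding and higher-order reflection in $s$ then give (a).

(b) Inserting $\kappa=-\dv(P/\sqrt{1+|P|^2})$, the equation for the gradient field $P$ becomes
\[
P_t+2|\nabla|^3P=\nabla\mathcal N(P),\qquad\mathcal N(0)=0 .
\]
Let $\mathcal X=C_tH^M\cap L^2_tH^{M+3/2}$. The case $j=M$ above and the Moser product and composition estimates give, for small $P$ and $\tilde P$,
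\[
\|\mathcal N(P)-\mathcal N(\tilde P)\|_{L^2_tH^{M-1/2}}\lesssim(\|P\|_{\mathcal X}+\|\tilde P\|_{\mathcal X})\|P-\tilde P\|_{\mathcal X}.
\]
On time intervals of length at most $1$, the energy estimate for $\partial_t+2|\nabla|^3$ bounds the $\mathcal X$ norm by the $H^M$ norm of the data plus the $L^2_tH^{M-3/2}$ norm of the forcing. The contraction principle gives existence, uniqueness in a small ball of $\mathcal X$, and Lipschitz dependence. Set $v(t)=v(t_0)+\int_{t_0}^tV$.

From $\|V\|_{H^{M-5/2}}\lesssim\delta$ we get $\|P_t\|_{H^{M-7/2}}+\|\kappa_t\|_{H^{M-9/2}}\lesssim\delta$. Differentiate the elliptic problem in time and take $j=M-5>d/2$. This gives $\|\hat g_t\|_{W^{1,\infty}}\lesssim\delta$. Since $\hat g_t=g_t+V\partial_zg$ has boundary value $\kappa_t$, \eqref{gt} follows.
\end{proof}

\end{document}
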